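\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\hh}{\mathfrak h}
\newcommand{\mm}{\mathbf m}
\newcommand{\xx}{\mathbf x}
\newcommand{\cc}{\mathbf c}
\newcommand{\pp}{\mathbf p}
\newcommand{\ee}{\mathbf e}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Spectral gap of random PEPS]{Spectral gap of random\\ projected entangled pair states}
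\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the translation invariant projected entangled pair state generated by one Gaussian tensor, with physical dimension $d$ and bond dimension $D$, on a lattice of dimension at least two. For every $d\geq2$ and large $D$ we prove that, with high probability, this state is the unique ground state of a local parent Hamiltonian whose gap is bounded below uniformly in the size of the system. Its correlation length is bounded independently of $D$. Earlier results on the gap required $d$ to grow like a power of $D$. The proof rests on operator norm estimates for entry permutations of a single random matrix.
\end{abstract}
\maketitle

\section{Introduction}

Fix $\nu\geq2$ and a linear map $A:(\C^D)^{\otimes2\nu}\to\C^d$. Give each site of $\Z^\nu$ a physical space $\C^d$ and $2\nu$ copies of $\C^D$, called legs, one pointing to each neighbour. Two legs facing each other form a bond. For a finite set of sites $R$, let $\cV_R$ be the tensor product of the legs pointing out of $R$, and define
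\[
V_R:\cV_R\to(\C^d)^{\otimes R},\qquad
V_R\,\xi=A^{\otimes R}\Big(\xi\otimes\bigotimes_{\text{bonds in }R}\beta\Big),\qquad
\beta=D^{-1/2}\sum_{i=1}^De_i\otimes e_i .
\]
On the torus $(\Z/N\Z)^\nu$ no legs point out, and the same formula gives a vector $\psi_N$. This is the \emph{projected entangled pair state} (PEPS) generated by $A$. For a cube $\Lambda$ let $h_\Lambda$ be the projection onto $(\Ran V_\Lambda)^\perp$. The sum of all translates of $h_\Lambda$ annihilates $\psi_N$ and is called a \emph{parent Hamiltonian}. In this paper the entries of $A$ are independent centred complex Gaussian variables. Up to a scalar, $A$ is then uniformly distributed on the unit sphere.

PEPS are a standard description of ground states of lattice systems, see \cite{CPSV}. In one dimension a generic tensor has a gapped parent Hamiltonian \cite{FNW}. In two dimensions there are PEPS with power law correlations \cite{VWPC}, and the existence of a gap is undecidable \cite{Scarpa}. One therefore asks whether a \emph{typical} PEPS is gapped and has exponentially decaying correlations.

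Lancien and P\'erez-Garc\'ia \cite{LPG} studied this question for the model above with $\nu=2$. They obtained a gap when $d$ exceeds a large power of $D$. They also obtained decay of correlations in a regime where $d$ and $D$ grow polynomially with $N$. If $d$ is a large multiple of $D^{2\nu}$, then $A$ is close to a multiple of an isometry, and a perturbation argument as in \cite{SPC} gives a gap. In applications, however, $d$ is fixed by the physical system and $D$ is large, so $A$ is far from injective. For this regime Jia and Capel \cite{JC} proved generic uniqueness of the ground state, and Gonz\'alez-Garc\'ia et al.\ \cite{GG} predicted a short correlation length from replica and numerical computations. As far as we know, neither the gap nor the decay of correlations has been proved there. The results of \cite{JL,HJL} on typical gaps concern a different model, in which the interaction is a random projection of small rank.

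We answer the question for every $d\geq2$ and large $D$. Put
\begin{equation}\label{eq:k}
k=\Big\lceil\frac{2\nu\log D}{\log d}\Big\rceil,\qquad \ell=5k,
\end{equation}
and let $H_N$ be the parent Hamiltonian on $(\Z/N\Z)^\nu$ given by cubes of side $4\ell$. We say that an event has \emph{overwhelming probability} if its probability is at least $1-\exp(-D^c)$ for all $d\geq2$ and $D\geq D_0$. Here and below $c$, $K$ and $D_0$ are positive constants that depend only on $\nu$.

\begin{theorem}\label{thm:gap}
With overwhelming probability the following holds for all $N\geq5\ell$. The vector $\psi_N$ is non-zero, it spans the kernel of $H_N$, and all non-zero eigenvalues of $H_N$ are at least $1/2$.
\end{theorem}

The range of the interaction has the smallest possible order, see Remark \ref{rem:range}. Let $\langle\,\cdot\,\rangle$ denote the expectation in the state $\psi_N/\|\psi_N\|$.

\begin{theorem}\label{thm:corr}
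With overwhelming probability the following holds for all $N\geq5\ell$. If $O$ and $O'$ act on sets of sites $\Sigma$ and $\Sigma'$ at $\ell^\infty$--distance $r\geq8\ell$, then
\[
\big|\langle OO'\rangle-\langle O\rangle\langle O'\rangle\big|
\leq K^{|\Sigma|+|\Sigma'|}\,\|O\|\,\|O'\|\,\min(d,D)^{-cr}.
\]
\end{theorem}

Both theorems follow from a description of the tensor after coarse graining. By a \emph{block} we mean a box in $\Z^\nu$ whose side lengths lie between $\ell$ and $2\ell$.

\begin{theorem}\label{thm:block}
With overwhelming probability, for every block $R$ we have
\[
V_R=W_R\,C_R^{1/2},\qquad \|W_R^*W_R-1\|\leq D^{-1/10}.
\]
Here $C_R$ is a tensor product of $2^\nu$ positive invertible operators, each of which acts only on boundary legs of the cube of side $k$ at one corner of $R$.
\end{theorem}

Thus a random PEPS is a small local deformation of a product of states placed at the points where blocks meet. Such products are known as corner double line states \cite{GW}, and their deformations as semi-injective PEPS \cite{MGSC}. Table \ref{table:1} compares the regimes. We do not compute $D_0$, and we make no claim when $d$ and $D$ are both small.

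\begin{table}[h]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
Regime & Gap & Decay of correlations & Source\\
\hline
$d\geq$ a large power of $D$ & \checkmark & \checkmark & \cite{LPG}\\
$d,D$ suitable powers of $N$ & & \checkmark & \cite{LPG}\\
$d\geq KD^{2\nu}$ & \checkmark & \checkmark & method of \cite{SPC}\\
$d\geq2$, $D\geq D_0$ & \checkmark & \checkmark & this paper\\
\hline
\end{tabular}
\medskip
\caption{Results on random translation invariant PEPS.}
\label{table:1}
\end{table}

Our starting point is an idea of Mingo, Popa and Szpojankowski \cite{MPS}. They showed that suitable entry permutations of \emph{one} Haar unitary matrix, such as partial transposes and the mixing map, behave like free circular elements. Their proof exposes the indices one at a time and gains a power of the dimension at each mismatch. A translation invariant PEPS is made entirely of entry permuted copies of one random matrix, so the same mechanism should apply to it. We need it in operator norm and for a number of copies that grows with $D$, whereas \cite{MPS} treats moments of fixed order. Lemma \ref{lem:count} is the corresponding count, and Lemma \ref{lem:strong} is the corresponding freeness statement.

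Several other ideas are borrowed. Moments of networks of fixed size are governed by minimal cuts, for independent tensors \cite{Hayden} and also for identical ones \cite{Hastings}. Bounding a matrix chaos by its flattenings goes back to \cite{HP}. Norm estimates through Fock space operators and approximate Toeplitz relations appear in \cite{BKNPW1,BKNPW2,Shl}, and strong convergence of \emph{independent} matrices on overlapping tensor factors is proved in \cite{CGVvH}. The principle that a factorization of $V_R^*V_R$ leads to a gap is from \cite{KLP}. Two things have to be added. The estimates must not lose even a constant factor per site, because a site only gains $d^{-1/2}$. Also, the corners of a block are not small perturbations when $d$ is small, and we must prove that they are invertible.

The paper has five further sections. Section 2 fixes the notation and recalls the Fock space tools. In Section 3 we estimate networks of creation and annihilation operators. In Section 4 we sum these estimates and show that only the corners of a block matter. Section 5 treats the corners and completes the proof of Theorem \ref{thm:block}. Theorems \ref{thm:gap} and \ref{thm:corr} are deduced in Section 6.

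\section{Background and notation}

The constants $c$ and $K$ may change from line to line, and $D$ is always large in terms of $\nu$. We write $\N=\{1,2,\dots\}$ and $[t]=\{1,\dots,t\}$. The unit vectors of $\Z^\nu$ are $\ee_1,\dots,\ee_\nu$, and $\#(S)$ is the number of connected components of $S\subset\Z^\nu$. We normalize $A$ so that its entries are $d^{-1/2}g_{s,y}$, where $s\in[d]$, $y\in[D]^{2\nu}$ and the $g_{s,y}$ are standard complex Gaussian variables. Put
\[
\alpha=2^{-\nu-3},\qquad n=\lfloor D^\alpha\rfloor .
\]
By \eqref{eq:k} we have $d^k\geq D^{2\nu}$. A block has at most $K\log^\nu D\leq n$ sites.

\subsection{Blocks and gates}
A \emph{line} of a box $R$ is a maximal segment of $R$ parallel to an axis. Each line carries two factors of $\cV_R$, one at each end.

\begin{definition}\label{def:gates}
Let $R$ be a block. For $0\leq j\leq k$ let $Q_j$ be the union of the $2^\nu$ cubes of side $j$ at the corners of $R$.
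\begin{enumerate}
\item A leg of $v\in Q_k$ is \emph{outer} if it points to the nearer end of its line, and \emph{inner} otherwise. The \emph{gate}
\[
X_v:(\C^D)^{\otimes\nu}\to\C^d\otimes(\C^D)^{\otimes\nu}
\]
is the tensor $D^{-\nu/2}A$, read with the outer legs as inputs and the inner legs as outputs. It acts on the factors of $\cV_R$ at the nearer ends of the $\nu$ lines through $v$, and it creates the physical space of $v$.
\item A set $\mu\subset Q_k$ is \emph{cornered} if, with each of its sites, it contains the $\nu$ segments joining that site to the nearer ends of its lines. We then write $X_\mu$ for the product of the gates $X_v$, $v\in\mu$, in which gates closer to a corner act first.
\item We put $C_{R,j}=X_{Q_j}^*X_{Q_j}$. In particular $C_{R,0}=1$.
\end{enumerate}
\end{definition}

Gates at different corners are partial transposes of each other, and they act on different factors of $\cV_R$. Hence $C_{R,j}$ is a tensor product of an identity and $2^\nu$ \emph{corner operators}. These all have the same law and do not depend on $R$.

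Let $\mu$ be cornered. Each line meets $R\setminus\mu$ in one segment, which covers more than half of the line. So $R\setminus\mu$ is connected, and we may identify $\cV_{R\setminus\mu}$ with $\cV_R$. Each bond of $R$ that is not a bond of $R\setminus\mu$ contains exactly one inner leg of a site of $\mu$. Therefore
\begin{equation}\label{eq:peel}
V_R=V_{R\setminus\mu}\,X_\mu .
\end{equation}
This identity remains true when different tensors are placed at different sites.

\subsection{Gaussian matrices as operators on Fock space}
Let $\hh=\C^d\otimes(\C^D)^{\otimes2\nu}$ and let $\cF$ be the symmetric Fock space over $\hh$. A particle thus has a physical factor and $2\nu$ legs, just like a site. The Wiener--It\^o isomorphism \cite{Janson} identifies the $L^2$ space of $g$ with $\cF\otimes\cF$. The constant $1$ becomes the vacuum, and multiplication by $g_{s,y}$ becomes $a^*_{s,y}+b_{s,y}$. Here $a$ and $b$ are the annihilation operators of the two factors. Accordingly we write
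\[
A=A^++A^-,\qquad X_v=X_v^++X_v^-,
\]
where the entries of the first term contain $a^*$ and those of the second contain $b$. All these entries commute.

For a matrix $Y$ whose entries are polynomials in creation and annihilation operators, $\|Y\|_n$ denotes the norm of its restriction to vectors with at most $n$ particles.

\begin{lemma}\label{lem:transfer}
Let $Y$ be a self-adjoint $M\times M$ random matrix whose entries are polynomials of degree at most $q$ in $g$ and $\bar g$. Suppose that $|\langle\xi,Y\xi\rangle|\leq t\|\xi\|^2$ for all $\xi\in\C^M\otimes\cF\otimes\cF$ with at most $n$ particles. Then for $t'>t$,
\[
\mathbb P(\|Y\|\geq t')\leq M\,(t/t')^{2\lfloor n/q\rfloor}.
\]
\end{lemma}

\begin{proof}
Let $p=\lfloor n/q\rfloor$. The vectors $Y^j(e_i\otimes1)$ with $j\leq p$ have at most $n$ particles, and the compression of $Y$ to such vectors has norm at most $t$. Hence $\mathbb E\Tr Y^{2p}=\sum_i\|Y^p(e_i\otimes1)\|^2\leq Mt^{2p}$. Now use Markov's inequality.
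\end{proof}

We shall also use that, for matrices $Z_{yy'}$,
\begin{equation}\label{eq:second}
\Big\|\sum_{y,y'}Z_{yy'}\otimes f_y^*f_{y'}\Big\|_n\leq n\,\Big\|\sum_{y,y'}Z_{yy'}\otimes|y\rangle\langle y'|\Big\|,
\end{equation}
where $f_y$ runs over the annihilation operators of both factors. Indeed, on $m$ particles the operator on the left is a sum of $m$ copies of the operator on the right.

\subsection{Graph independent circular elements}\label{sec:graph}
Fix $d$. Call two sites of $\N^\nu$ \emph{collinear} if they differ in at most one coordinate. Consider the monoid with $2d$ generators at each site of $\N^\nu$, whose only relations say that generators at non-collinear sites commute. Left multiplication gives isometries $\lambda_{s,v}$ and $\rho_{s,v}$ on the $\ell^2$ space $\mathcal H$ of this monoid, where $s\in[d]$ and $v\in\N^\nu$. Any two distinct isometries $u,u'$ from this list satisfy
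\begin{equation}\label{eq:rel}
\begin{aligned}
&u^*u'=0&&\text{if their sites are collinear,}\\
&uu'=u'u,\quad u^*u'=u'u^*&&\text{otherwise.}
\end{aligned}
\end{equation}
We need two known facts.

\begin{enumerate}
\item The relations \eqref{eq:rel} are universal, by Crisp and Laca \cite[Theorem 24]{CL}. That is, suppose that a family of isometries, indexed by finitely many of the generators, satisfies \eqref{eq:rel}. Then the norm of any $*$--polynomial in this family is at most the norm of the same polynomial on $\mathcal H$.
\item The operators $\cc_{s,v}=\lambda_{s,v}+\rho_{s,v}^*$ are circular, so they have trivial kernel and dense range. The empty word $\Omega$ defines a faithful normal trace $\tau$ on the von Neumann algebra $\mathcal N$ that they generate, which is a graph product \cite{Mlot,CF}.
\end{enumerate}
For a positive $y\in\mathcal N$ we write $\rk y$ for the trace of its support projection.

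\section{Networks of creation and annihilation operators}

For $\mu\subset R$ let $V_{R,\mu}$ be defined like $V_R$, with $A^-$ at the sites of $\mu$ and $A^+$ at the other sites. Then
\begin{equation}\label{eq:expand}
V_R=\sum_{\mu\subset R}V_{R,\mu}.
\end{equation}
We write $V_S^+$ for $V_{S,\emptyset}$. A \emph{run} of a subset of $R$ is a maximal segment of that subset within a line. The aim of this section is the following proposition.

\begin{proposition}\label{prop:terms}
Let $R$ be a block.

$1^{\mathrm o}$ Let $\mu\subset R$ and $S=R\setminus\mu$, and let $r_L$ be the number of runs of $S$ in the line $L$. Then
\[
\|V_{R,\mu}\|_n\leq2\,(2n)^{(\#(\mu)+\#(S))/2}\,d^{-|\mu|/2}\prod_LD^{1-r_L}.
\]

$2^{\mathrm o}$ Let $S\subset R$ be connected, with $|S|\geq k$. If $\xi$ has at most $2n$ particles, then
\[
\big|\,\|V_S^+\xi\|^2-\|\xi\|^2\big|\leq D^{-1/4}\|\xi\|^2 .
\]

$3^{\mathrm o}$ If $\mu$ is cornered, then $\|V_{R,\mu}\|_n\leq2d^{-|\mu|/2}$.
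\end{proposition}

The point of $1^{\mathrm o}$ is that the factor $\sqrt{2n}$ is paid once per component and not once per site. We first set up the count behind $1^{\mathrm o}$ and $2^{\mathrm o}$.

\begin{notation}\label{not:count}
Let $I$ be a set of particles, and let $\mathcal M$ be a collection of disjoint pairs of legs in $\hh^{\otimes I}$. Let $S$ be a set of sites. An injection $\sigma:S\to I$ sends each leg of $v\in S$ to the corresponding leg of $\sigma(v)$, so it sends the bonds of $S$ to disjoint pairs of legs. A bond is \emph{kept} if its image belongs to $\mathcal M$. It is \emph{free} if its image is disjoint from all pairs in $\mathcal M$. Otherwise it is \emph{broken}.

Let $P_\sigma$ be the product, over the free bonds, of the projections onto $\beta$ on their images. Put
\[
\Xi_\sigma=D^{-(\text{number of broken bonds})/2}\,P_\sigma .
\]
\end{notation}

\begin{lemma}\label{lem:count}
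Let $|I|\leq3n$, and suppose that $S_0\subset S$ meets every component of $S$. Then for every injection $\sigma_0:S_0\to I$,
\[
\sum_{\sigma\text{ extends }\sigma_0}\Xi_\sigma\leq2\,\Xi_{\sigma_0}.
\]
In particular $\sum_\sigma\Xi_\sigma\leq2|I|^{\#(S)}$.
\end{lemma}

\begin{proof}
We expose the values of $\sigma$ one at a time. Let $v'\in S\setminus S_0$ be a neighbour of $v\in S_0$, and extend $\sigma_0$ by $v'\mapsto i$. The operator of this extension is at most $\Xi_{\sigma_0}q_i$. Here $q_i$ is $1$, a projection onto $\beta$, or $D^{-1/2}$, according as the bond $vv'$ is kept, free or broken. Each $q_i$ commutes with $\Xi_{\sigma_0}$.

Consider the leg of $\sigma_0(v)$ used by this bond. If it belongs to a pair of $\mathcal M$, then no $i$ makes the bond free and at most one makes it kept. If it does not, then no $i$ makes the bond kept. In that case any two of the projections $q_i$ share exactly one leg, so $\|q_iq_{i'}\|=1/D$, and the sum of these projections has norm at most $1+|I|/D$. In both cases
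\[
\sum_iq_i\leq1+2|I|D^{-1/2}.
\]
There are at most $3n$ steps, and $(1+6nD^{-1/2})^{3n}\leq2$. For the last claim let $S_0$ consist of one site from each component.
\end{proof}

Define $\mathbf a_S:\cF\to\hh^{\otimes S}\otimes\cF$ by
\[
\mathbf a_S\,\eta=\sum_{(y_v)}\Big(\bigotimes_{v\in S}e_{y_v}\Big)\otimes\Big(\prod_{v\in S}a_{y_v}\Big)\eta ,
\]
where each $y_v$ runs over the basis of $\hh$. Define $\mathbf b_S$ in the same way. On symmetric tensors of order $m\geq|S|$, the map $\mathbf a_S$ is $\sqrt{m!/(m-|S|)!}$ times the inclusion.

\begin{proof}[Proof of $1^{\mathrm o}$ of Proposition \ref{prop:terms}]
We have $V_{R,\mu}=\mathbf a_S^*F\,\mathbf b_\mu$ for a scalar matrix
\[
F:\cV_R\otimes\hh^{\otimes\mu}\to(\C^d)^{\otimes R}\otimes\hh^{\otimes S}.
\]
It is the tensor product of the following maps.
\begin{itemize}
\item A site of $S$ gives the unit vector $d^{-1/2}\sum_se_s\otimes e_s$. A site of $\mu$ gives $d^{-1/2}\id$.
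\item A bond within $S$ gives $\beta$, and a bond within $\mu$ gives $\beta^*$. A bond between $\mu$ and $S$ gives $D^{-1/2}\id$.
\item A boundary leg at a site of $S$ gives $\id$. One at a site of $\mu$ gives $D^{1/2}\beta^*$.
\end{itemize}
On a line $L$, the number of ends lying in $\mu$ minus the number of bonds between $\mu$ and $S$ equals $2-2r_L$. Hence $\|F\|=d^{-|\mu|/2}\prod_LD^{1-r_L}$.

Let $\Pi_S$ be the projection of $\hh^{\otimes S}$ onto $\beta$ on all bonds of $S$, and define $\Pi_\mu$ likewise. Then $F=\Pi_SF\,\Pi_\mu$. Use Notation \ref{not:count} with $I=[m]$ and $\mathcal M=\emptyset$. For a symmetric tensor $\eta$ of order $m\leq2n$, Lemma \ref{lem:count} gives
\[
\|\Pi_S\mathbf a_S\eta\|^2=\sum_{\sigma}\langle\eta,\Xi_\sigma\eta\rangle\leq2(2n)^{\#(S)}\|\eta\|^2 .
\]
The same holds for $\Pi_\mu\mathbf b_\mu$. Since $V_{R,\mu}=(\Pi_S\mathbf a_S)^*F\,(\Pi_\mu\mathbf b_\mu)$ and $|S|\leq n$, the claim follows.
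\end{proof}

\begin{proof}[Proof of $2^{\mathrm o}$ of Proposition \ref{prop:terms}]
The operator $V_S^+=\mathbf a_S^*F$ adds $|S|$ particles to the first Fock space. So we may assume that $\xi$ is a unit vector with exactly $m\leq2n$ particles in that space. By the list above $F$ is now an isometry. Put $\Psi=F\xi$ and $I=S\sqcup[m]$. Then
\begin{equation}\label{eq:perm}
\|V_S^+\xi\|^2=\frac1{m!}\sum_\pi\langle\Psi,U_\pi\Psi\rangle ,
\end{equation}
where $\pi$ runs over the permutations of $I$ and $U_\pi$ permutes the particles. The permutations that fix $S$ pointwise contribute $1$.

Let $\mathcal M$ be the set of bonds of $S\subset I$. For an injection $\sigma:S\to I$, let $E_\sigma$ be the projection onto $\beta$ on the images of all bonds, and onto $d^{-1/2}\sum_se_s\otimes e_s$ on each pair formed by the physical space of $v$ and the physical factor of $\sigma(v)$. For a permutation $\pi$ we write $E_\pi$ and $P_\pi$ for the operators given by $\pi|_S$. We have $E_\id\Psi=\Psi$ and $U_\pi E_\id U_\pi^*=E_\pi$. Put $\theta_\sigma=\|E_\id E_\sigma\|$, and note that $\theta_\pi=\theta_{\pi^{-1}}$. We claim that
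\begin{equation}\label{eq:theta}
\theta_\sigma\leq d^{-|\{v:\,\sigma(v)\neq v\}|/2}\,D^{-(\text{number of broken bonds})/2}.
\end{equation}
Indeed, the pairs of legs of $E_\id$ and of $E_\sigma$ form alternating paths and cycles, and the norm factorizes over these. A path of $t$ pairs contributes $D^{-\lfloor t/2\rfloor}$, and a cycle of $t$ pairs contributes $D^{1-t/2}$. Broken bonds lie on paths with $t\geq2$ or on cycles with $t\geq4$. Each of these contains at most $\lceil t/2\rceil$ pairs coming from $\sigma$, which gives the power of $D$. The same argument for the physical pairs gives the power of $d$.

The projection $P_\pi$ is a product of factors of $E_\pi$ that are disjoint from those of $E_\id$. Likewise $P'=U_\pi P_{\pi^{-1}}U_\pi^*$ is a product of factors of $E_\id$ that are disjoint from those of $E_\pi$. So $E_\id E_\pi=P_\pi E_\id E_\pi P'$, and
\[
|\langle\Psi,U_\pi\Psi\rangle|=|\langle\Psi,E_\id E_\pi U_\pi\Psi\rangle|
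\leq\tfrac12\theta_\pi\big(\|P_\pi\Psi\|^2+\|P_{\pi^{-1}}\Psi\|^2\big).
\]
Each injection extends to $m!$ permutations. By \eqref{eq:perm} and \eqref{eq:theta},
\[
\big|\,\|V_S^+\xi\|^2-1\big|\leq\sum_{\sigma\neq\id}d^{-|\{v:\,\sigma(v)\neq v\}|/2}\,\langle\Psi,\Xi_\sigma\Psi\rangle .
\]
By Lemma \ref{lem:count}, the injections without fixed points contribute at most $6n\,d^{-k/2}\leq6nD^{-\nu}$. Any other $\sigma\neq\id$ fixes some site $v$ and moves a neighbour $v'$, because $S$ is connected. The bond $vv'$ is then broken. There are at most $2\nu n\cdot3n$ choices of $v$, $v'$ and $\sigma(v')$. By Lemma \ref{lem:count} with $S_0=\{v,v'\}$, each choice contributes at most $2D^{-1/2}$. Since $n\leq D^{1/32}$, the total is at most $D^{-1/4}$.
\end{proof}

\begin{proof}[Proof of $3^{\mathrm o}$ of Proposition \ref{prop:terms}]
Write $X_v^-=(dD^\nu)^{-1/2}\sum|z\rangle\langle x|\otimes b_{z,x}$, where $x\in[D]^\nu$ and $z\in[d]\times[D]^\nu$. The commutation relations give
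\[
X_v^-(X_v^-)^*=\frac1d+\frac1{dD^\nu}\sum_{x,z,z'}|z\rangle\langle z'|\otimes b^*_{z',x}b_{z,x}.
\]
For the last sum, the operator on the right of \eqref{eq:second} is a flip of two tensor factors. Hence $\|X_v^-\|_n^2\leq d^{-1}(1+nD^{-\nu})$. By \eqref{eq:peel}, $V_{R,\mu}$ is the product of $V^+_{R\setminus\mu}$ and $|\mu|\leq n$ such gates. It remains to apply $2^{\mathrm o}$.
\end{proof}

\section{Asymptotic factorization of a block}

In this section we show that $V_R^*V_R$ is determined by the corners of $R$.

\begin{proposition}\label{prop:factor}
With overwhelming probability, for all blocks $R$ and all $0\leq j\leq k$,
\[
\|V_R^*V_R-C_{R,j}\|\leq K\big(d^{-(j+1)/4}+D^{-1/8}\big).
\]
\end{proposition}

To sum the series \eqref{eq:expand} we need two combinatorial lemmas. Call a run of $\mu$ \emph{interior} if it contains neither end of its line. Let $\iota(\mu)$ be the number of interior runs in all directions. With $r_L$ as above, $\iota(\mu)=\sum_L\max(r_L-1,0)$.

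\begin{lemma}\label{lem:comp}
If $R$ is a block and $\mu\subset R$, then
\[
\#(\mu)\leq2^\nu+\iota(\mu),\qquad
\#(R\setminus\mu)\leq1+2\iota(\mu)+2\nu|\mu|/\ell .
\]
\end{lemma}

\begin{proof}
In a component of $\mu$ without interior runs we can move to the boundary in each direction in turn. Such a component therefore contains a corner of $R$, which gives the first bound.

Call a run of $R\setminus\mu$ short if it covers at most half of its line. In a component of $R\setminus\mu$ without short runs we can move each coordinate in turn to a fixed middle value. So there is at most one such component. The lines with $r_L\geq2$ carry at most $2\iota(\mu)$ runs of $R\setminus\mu$. A line with $r_L=1$ whose run is short contains at least $\ell/2$ sites of $\mu$, so there are at most $2\nu|\mu|/\ell$ such lines.
\end{proof}

The next lemma says that sets with few interior runs have no entropy per site. This is what allows small values of $d$.

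\begin{lemma}\label{lem:entropy}
For $h\geq0$ and $\varepsilon>0$ there is a constant $Z(h,\varepsilon)$ with the following property. If $R\subset\Z^h$ is a box with sides at most $M$ and $0\leq u\leq M^{-h-1}$, then, with $0^0=1$,
\[
\sum_{\mu\subset R}e^{-\varepsilon|\mu|}u^{\iota(\mu)}\leq Z(h,\varepsilon).
\]
\end{lemma}

\begin{proof}
We use induction on $h$, with $Z(0,\varepsilon)=2$. Choose $p$ with $\sum_{t\geq p}e^{-\varepsilon t/4}\leq1$. Slice $R$ into layers orthogonal to $\ee_h$. If there are at most $2p$ layers, the sum is at most $Z(h-1,\varepsilon)^{2p}$. Otherwise $\mu$ is determined by the following data:
\begin{enumerate}
\item its intersections $\mu_1,\dots,\mu_{2p}$ with the first $p$ and the last $p$ layers;
\item for each end of a line in direction $\ee_h$ whose $p$ extreme sites lie in $\mu$, the length $t\geq p$ of the run containing that end;
\item the set $\mathcal I$ of interior runs in direction $\ee_h$.
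\end{enumerate}
The lengths in (2) add up to at most $2|\mu|$. Hence
\[
|\mu|\geq\tfrac12\sum_i|\mu_i|+\tfrac14\sum t,\qquad
\iota(\mu)\geq\sum_i\iota(\mu_i)+|\mathcal I| .
\]
For fixed data (1), the sum over the data (2) is at most $1$, and the sum over the data (3) is at most $(1+u)^{M^{h+1}}\leq e$. The whole sum is therefore at most $e\,Z(h-1,\varepsilon/2)^{2p}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:factor}]
At most $\nu|\mu|/\ell$ lines have $r_L=0$, so $\prod_LD^{1-r_L}\leq D^{\nu|\mu|/\ell-\iota(\mu)}$. We insert this and Lemma \ref{lem:comp} in part $1^{\mathrm o}$ of Proposition \ref{prop:terms}. Using $2n\leq D^{1/6}$ and $D^{2\nu/\ell}\leq d^{1/5}$, we get
\begin{equation}\label{eq:term}
\|V_{R,\mu}\|_n\leq2(2n)^{2^\nu}D^{-3\iota(\mu)/4}d^{-|\mu|/4}
\leq KD^{1/8}D^{-3\iota(\mu)/4}d^{-|\mu|/4}.
\end{equation}

Call $\mu$ good if $\iota(\mu)=0$ and $|\mu|\leq k$. Note that $d^{-k/8}\leq D^{-1/4}$. So if $\mu$ is not good, the right side of \eqref{eq:term} is at most $KD^{-1/8}D^{-\iota(\mu)/2}2^{-|\mu|/8}$. Lemma \ref{lem:entropy} with $u=D^{-1/2}$ gives
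\[
\sum_{\mu\text{ not good}}\|V_{R,\mu}\|_n\leq KD^{-1/8}.
\]
If $\mu$ is good, each of its runs contains an end of its line and has at most $|\mu|\leq k$ sites. So $\mu$ is cornered and lies in $Q_{|\mu|}$. Part $3^{\mathrm o}$ of Proposition \ref{prop:terms} and Lemma \ref{lem:entropy} with $u=0$ give, for $t\geq0$,
\[
\sum_{\mu\text{ good},\ |\mu|\geq t}\|V_{R,\mu}\|_n\leq Kd^{-t/4}.
\]
In particular $\|V_R\|_n\leq K$. By \eqref{eq:peel}, the terms of \eqref{eq:expand} with $\mu\subset Q_j$ add up to $V^+_{R\setminus Q_j}X_{Q_j}$. Writing $\delta=d^{-(j+1)/4}+D^{-1/8}$, we conclude that
\[
\|V_R-V^+_{R\setminus Q_j}X_{Q_j}\|_n\leq K\delta .
\]

Let $\xi$ be a unit vector with at most $n$ particles. Then $X_{Q_j}\xi$ has at most $2n$ particles, so part $2^{\mathrm o}$ of Proposition \ref{prop:terms} applies to it. It gives first $\|X_{Q_j}\xi\|\leq K$, and then
\[
\big|\,\|V_R\xi\|^2-\|X_{Q_j}\xi\|^2\big|\leq K\delta .
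\]
Now apply Lemma \ref{lem:transfer} to $V_R^*V_R-C_{R,j}$ with $t'=2t$. The degree of this matrix and the logarithm of its size are at most $K\log^\nu D$. The number of values of $j$ and of shapes of $R$ is at most a power of $\log D$, so a union bound finishes the proof.
\end{proof}

\section{Invertibility of the corner operators}

If $d$ exceeds a large constant, Proposition \ref{prop:factor} with $j=0$ already bounds $V_R^*V_R$ from below. For the remaining values of $d$ we prove the following.

\begin{proposition}\label{prop:corner}
Fix $d\geq2$. There are $\gamma>0$ and $j_0$ with the following property. For each $j\geq j_0$ and all sufficiently large $D$, with probability at least $1-\exp(-D^{\alpha/2})$, we have $C_{R,j}\geq\gamma$ for all blocks $R$.
\end{proposition}

It is essential that $\gamma$ does not depend on $j$. Bounding the $j^\nu$ gates of a corner one by one would only give $e^{-Kj^\nu}$.

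We first pass to the limit $D\to\infty$. Identify one corner cube with $[j]^\nu$, the corner being $o=(1,\dots,1)$. Its gates are $X_v=d^{-1/2}\sum_se_s\otimes\big(\lambda^D_{s,v}+(\rho^D_{s,v})^*\big)$, where
\[
\lambda^D_{s,v}=D^{-\nu/2}\sum_{x,y\in[D]^\nu}|y\rangle\langle x|_v\otimes a^*_{s,x,y},\qquad
\rho^D_{s,v}=D^{-\nu/2}\sum_{x,y\in[D]^\nu}|x\rangle\langle y|_v\otimes b^*_{s,x,y}.
\]
The subscript $v$ means that the matrix acts on the $\nu$ lines through $v$. For different $v$ these are entry permutations of the same matrix. In the limit they behave as if they were independent.

\begin{lemma}\label{lem:strong}
For fixed $d$ and $j$ and every $*$--polynomial $P$,
\[
\limsup_{D\to\infty}\|P(\lambda^D,\rho^D)\|_n\leq\|P(\lambda,\rho)\| .
\]
\end{lemma}

\begin{proof}
Let $u,u'$ be two of the operators $\lambda^D,\rho^D$, possibly equal. Suppose that their sites have $t$ lines in common. Thus $t=\nu$ for equal sites, $t=1$ for distinct collinear sites, and $t=0$ otherwise. The commutation relations give $u^*u'=T_0+T_1$, where $T_0$ is the commutator term and $T_1$ is normally ordered.

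The term $T_0$ vanishes unless $u$ and $u'$ have the same type and the same $s$. In that case it is $D^{-\nu}$ times a tensor product over the $\nu$ directions. A common line gives $D\cdot\id$, and two distinct lines give their flip. So $T_0=1$ if $u=u'$. Otherwise $\|T_0\|\leq D^{1-\nu}\leq1/D$.

For $T_1$, the operator on the right of \eqref{eq:second} is also $D^{-\nu}$ times a tensor product over the directions. A common line gives a permutation matrix. Two distinct lines give, up to the order of the factors,
\[
\sum_{x,y,x',y'\in[D]}|x\rangle\langle y|\otimes|y'\rangle\langle x'|\otimes|x'y'\rangle\langle xy| .
\]
This matrix of zeros and ones has at most $D$ ones in each row and column, so its norm is at most $D$. Hence $\|T_1\|_{2n}\leq2nD^{-t}$. Finally, if $t=0$ then $T_1=u'u^*$ and $uu'=u'u$.

So on vectors with at most $2n$ particles, the relations $u^*u=1$ and \eqref{eq:rel} hold up to errors $O(n/D)$. Fix a free ultrafilter along which the $\limsup$ is attained. Consider the bounded sequences $(\xi_D)$ in which $\xi_D$ has at most $n+O(1)$ particles, with the limiting inner product. On the resulting Hilbert space our operators induce isometries that satisfy \eqref{eq:rel} exactly. The claim follows from fact (1) of Section \ref{sec:graph}.
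\end{proof}

We now study the limit of a corner operator.

\begin{notation}
Order $\N^\nu$ coordinatewise. A set $U$ is \emph{convex} if $v\leq v'\leq v''$ and $v,v''\in U$ imply $v'\in U$. An \emph{ideal} of $U$ is a subset that is closed downwards in $U$. Define maps from $\mathcal H$ to $\C^d\otimes\mathcal H$ by
\[
\xx_v^+=d^{-1/2}\sum_se_s\otimes\lambda_{s,v},\qquad
\xx_v^-=d^{-1/2}\sum_se_s\otimes\rho_{s,v}^*,\qquad \xx_v=\xx_v^++\xx_v^- .
\]
Then $\xx_v^+$ is an isometry and $\xx_v^-(\xx_v^-)^*=1/d$. For a finite $U$ let $G_U$ be the product of the $\xx_v$, $v\in U$, with smaller sites acting first. Incomparable sites are not collinear, so the order among them does not matter. Put $\mm(U)=G_U^*G_U\in\mathcal N$.
\end{notation}

A corner operator of side $j$ is the polynomial $\mm([j]^\nu)$ evaluated at $\lambda^D,\rho^D$. If $v$ is minimal in $U$, then
\begin{equation}\label{eq:rec}
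\mm(U)=\xx_v^*\big(1\otimes\mm(U\setminus\{v\})\big)\xx_v=\frac1d\sum_s\cc_{s,v}^*\,\mm(U\setminus\{v\})\,\cc_{s,v}.
\end{equation}

\begin{lemma}\label{lem:series}
Let $U\subset\N^\nu$ be convex, with at most $q$ minimal elements. As a finite ideal $U'$ increases to $U$, the operators $\mm(U')$ converge in norm. The limit $\mm(U)$ has trace $1$ and satisfies \eqref{eq:rec}. Moreover there are numbers $\delta_t\to0$, depending only on $\nu$ and $q$, such that $\|\mm(U)-\mm(U')\|\leq\delta_t$ whenever $U'$ contains all ideals of $U$ with at most $t$ sites.
\end{lemma}

\begin{proof}
Expand $G_{U'}=\sum_{\mu\subset U'}G_{U',\mu}$, with $\xx^-$ on $\mu$ and $\xx^+$ elsewhere. If $\mu$ is not an ideal, then by convexity there are $v\in U'\setminus\mu$ and $i$ with $v+\ee_i\in\mu$. We can order the factors so that $v+\ee_i$ comes immediately after $v$, and then $G_{U',\mu}=0$ by \eqref{eq:rel}. For two ideals $\mu,\mu'$, the isometries at the sites outside $\mu\cup\mu'$ cancel in $G_{U',\mu}^*G_{U',\mu'}$. Hence
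\[
\mm(U')=\sum_{\mu,\mu'\subset U'\text{ ideals}}G_{\mu\cup\mu',\mu}^*\,G_{\mu\cup\mu',\mu'} .
\]
The terms do not depend on $U'$, and their norms are at most $d^{-(|\mu|+|\mu'|)/2}$.

A finite ideal of $U$ is determined by its intersections with the orthants based at the minimal elements of $U$. Each intersection is a translate of an ideal of $\N^\nu$, and such an ideal has no interior runs in any box $[M]^\nu$ containing it. Lemma \ref{lem:entropy} with $u=0$ therefore gives $\sum_\mu e^{-\varepsilon|\mu|}\leq Z(\nu,\varepsilon/q)^q$ for every $\varepsilon>0$. So the series converges absolutely, with uniformly small tails.

Equation \eqref{eq:rec} passes to the limit. Since $\xx_v^-\Omega=0$, we have $G_{U'}\Omega=G_{U',\emptyset}\Omega$, and so the trace is $1$.
\end{proof}

For $0\leq h\leq\nu$ we write $\N^h$ for $\N^h\times\{1\}^{\nu-h}$ and $[t]^h$ for $[t]^h\times\{1\}^{\nu-h}$. The next lemma says that the gate at the corner sees only the distribution of the rest.

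\begin{lemma}\label{lem:scalar}
If $\pp$ is a spectral projection of $\mm(\N^h\setminus\{o\})$, then $(\xx_o^+)^*(1\otimes\pp)\,\xx_o^+=\tau(\pp)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:series} and the spectral theorem, it is enough to prove $\lambda_{s,o}^*\,y\,\lambda_{s,o}=\tau(y)$ when $y$ is a power of $\mm(U)$ and $U=[t]^h\setminus\{o\}$. Expand $y$ into words in the isometries and their adjoints, and move adjoints to the right using \eqref{eq:rel}. Each word reduces either to $0$ or to $w_1w_2^*$, where $w_1,w_2$ are products of isometries at sites of $U$. Suppose that at least one letter survives. Then $\langle\Omega,w_1w_2^*\Omega\rangle=0$, and we must show that $\lambda_{s,o}^*w_1w_2^*\lambda_{s,o}=0$.

Let $v$ be minimal among the sites of the surviving letters, and fix a surviving letter at $v$. Suppose that $v'=v-\ee_i\in U$ for some $i$. All letters at $v'$ cancel in pairs, and none of them can pass a letter at $v$. So in the original word an even number of them stand to the right of the fixed letter. But within each factor $\mm(U)$ these two sites occur in the order $v',v,v,v'$, so this number is odd.

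This contradiction shows that $v$ is a neighbour of $o$. Thus $w_1$ or $w_2$ contains a letter at a site collinear with $o$, while neither contains a letter at $o$. By \eqref{eq:rel}, $\lambda_{s,o}^*w_1=0$ or $w_2^*\lambda_{s,o}=0$.
\end{proof}

\begin{lemma}\label{lem:inv}
For every $d\geq2$ and $0\leq h\leq\nu$, the operator $\mm(\N^h)$ is invertible.
\end{lemma}

\begin{proof}
For $h=0$ we have $\mm(\{o\})\geq(1-d^{-1/2})^2$. Let $h\geq1$ and assume the claim for $h-1$. Put
\[
\mm=\mm(\N^h),\qquad \mm'=\mm(\N^h\setminus\{o\}),\qquad \xx=\xx_o .
\]
The distribution of $\mm(U)$ does not change when $U$ is translated. Neither does its spectrum, since $\tau$ is faithful.

\emph{Step 1: $\rk\mm'\geq\rk\mm$.} A circular element $\cc$ has dense range, so $\rk(\cc^*y\cc)=\rk y$ for $y\geq0$. By \eqref{eq:rec}, removing a minimal site from $U$ cannot increase $\rk\mm(U)$. Hence $\rk\mm'\geq\rk\mm(U_t)$ for all $t\geq1$, where $U_t=\N^h\setminus[t]^{h-1}$.

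The set $U_t$ has $h$ minimal elements. Consider the boxes based at them,
\[
B_i=[t]^{h-1}+t\ee_i\quad(1\leq i<h),\qquad B_h=[t]^h+\ee_h .
\]
Their union is an ideal of $U_t$. Every other site of $U_t$ is the top of a segment of more than $t$ sites of $U_t$, so the union contains all ideals with at most $t$ sites. Sites in different boxes are incomparable, so the operators $\mm(B_i)$ commute. By Lemma \ref{lem:series} with $q=\nu$,
\[
\|\mm(U_t)-\mm(B_1)\cdots\mm(B_h)\|\leq\delta_t,\qquad
\|\mm(B_h)-\mm(\N^h+\ee_h)\|\leq\delta_t .
\]
By the induction hypothesis and Lemma \ref{lem:series}, there is $\eta\in(0,1]$ such that $\prod_{i<h}\mm(B_i)\geq\eta$ for all large $t$. Hence $\mm(U_t)\geq\eta\,\mm(\N^h+\ee_h)-2\delta_t$, and
\[
\rk\mm'\geq\rk\mm(U_t)\geq\tau\big(1_{(2\delta_t/\eta,\infty)}(\mm)\big).
\]
Now let $t\to\infty$.

\emph{Step 2: $\rk\mm'>1/d$.} Let $\pp$ be the support of $\mm'$, and suppose that $\tau(\pp)\leq1/d$. We claim that $\xx^*$ is injective on the range of $1\otimes\pp$. Let $\zeta$ be in this range, with $\xx^*\zeta=0$. Write $\zeta=\sum_i\zeta_i$, where $\zeta_i$ is supported on words with $i$ letters at $o$. The projection $\pp$ respects this grading, $(\xx^+)^*$ lowers it by one, and $(\xx^-)^*$ raises it by one. So $(\xx^-)^*\zeta_i=-(\xx^+)^*\zeta_{i+2}$, and Lemma \ref{lem:scalar} gives
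\[
d^{-1/2}\|\zeta_i\|\leq\tau(\pp)^{1/2}\|\zeta_{i+2}\|\leq d^{-1/2}\|\zeta_{i+2}\| .
\]
The norms $\|\zeta_i\|$ are square summable, so $\zeta=0$.

Thus the column $(1\otimes\pp)\xx$, whose entries lie in $\mathcal N$, has left support $1\otimes\pp$. By \eqref{eq:rec} its right support is the support of $\mm$. The two supports have the same trace, so $\rk\mm=d\,\rk\mm'$. Since $\rk\mm>0$ and $d\geq2$, this contradicts Step 1.

\emph{Step 3.} By Step 2 there is $\varepsilon>0$ such that $\pp=1_{[\varepsilon,\infty)}(\mm')$ has $\tau(\pp)>1/d$. By Lemma \ref{lem:scalar}, $(1\otimes\pp)\xx^+$ is $\tau(\pp)^{1/2}$ times an isometry. As $\|\xx^-\|=d^{-1/2}$, we obtain
\[
\mm\geq\varepsilon\,\xx^*(1\otimes\pp)\,\xx\geq\varepsilon\big(\tau(\pp)^{1/2}-d^{-1/2}\big)^2>0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:corner}]
By Lemmas \ref{lem:series} and \ref{lem:inv} there are $\eta,M>0$ such that $3\eta\leq\mm([j]^\nu)\leq M$ for all large $j$. Fix such a $j$, and let $C$ be a corner operator of side $j$. Lemma \ref{lem:strong} gives $\|M-C\|_n\leq M-2\eta$ for large $D$. The matrix $C$ has bounded degree, and its size is a fixed power of $D$. By Lemma \ref{lem:transfer}, the probability that $C\geq\eta$ fails is exponentially small in $n$. We take a union bound over the corners and put $\gamma=\eta^{2^\nu}$.
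\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:block}]
Let $K$ be the constant of Proposition \ref{prop:factor}. If $Kd^{-1/4}\leq1/4$, put $j=0$ and $\gamma=1$. For each of the finitely many other values of $d$, take $\gamma$ from Proposition \ref{prop:corner} and fix $j\geq j_0$ with $Kd^{-(j+1)/4}\leq\gamma/4$. Then $j\leq k$ for large $D$.

In all cases $C_{R,j}\geq\gamma\geq c$ with overwhelming probability. Put $C_R=C_{R,k}$. Proposition \ref{prop:factor}, applied to $k$ and to $j$, gives
\[
\|V_R^*V_R-C_R\|\leq2KD^{-1/8},\qquad C_R\geq\gamma/2 .
\]
So $W_R=V_RC_R^{-1/2}$ satisfies $\|W_R^*W_R-1\|\leq4K\gamma^{-1}D^{-1/8}\leq D^{-1/10}$.
\end{proof}

\section{Spectral gap and decay of correlations}

This section is deterministic, and its methods are standard. We assume the conclusion of Theorem \ref{thm:block} and put $\varepsilon=D^{-1/10}$.

Let $N\geq5\ell$. Cut $\Z/N\Z$ into $\lfloor N/\ell\rfloor$ intervals with lengths between $\ell$ and $2\ell$. This divides the torus into blocks. A \emph{junction} is a point where $2^\nu$ blocks meet. Assign each bond between two blocks, with both its legs, to a nearest junction. The factor of $C_R$ at a junction $p$ acts only on legs assigned to $p$. Apply the square roots of the $2^\nu$ factors at $p$ to the copies of $\beta$ assigned to $p$, and normalize. This gives a unit vector $\phi_p$. Up to a non-zero scalar,
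\begin{equation}\label{eq:cdl}
\psi_N=\Big(\bigotimes_RW_R\Big)\bigotimes_p\phi_p .
\end{equation}
In particular $\psi_N\neq0$.

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Let $\Lambda_p$ be the union of the blocks at $p$. Let $\mathcal G_p$ be the image, under the product of the $W_R$ with $R\subset\Lambda_p$, of all vectors of the form $\phi_p\otimes\xi$. Let $f_p$ be the projection onto $\mathcal G_p^\perp$. The bonds assigned to $p$ lie inside $\Lambda_p$, so $\Ran V_{\Lambda_p}\subset\mathcal G_p$. Each $\Lambda_p$ lies in the cube of side $4\ell$ with the same lowest corner, and these cubes are distinct. Hence
\[
H_N\geq H':=\sum_pf_p,\qquad H_N\psi_N=0 .
\]
It is enough to show that $H'$ has a one dimensional kernel and no eigenvalue in $(0,1/2)$.

Write $W_R=J_RT_R$, where $J_R$ is an isometry, $T_R>0$ and $\|T_R-1\|\leq\varepsilon$. The projections $J_RJ_R^*$ commute with all $f_p$, and $f_p\geq1-J_RJ_R^*$ if $R\subset\Lambda_p$. So $H'\geq1$ on the orthogonal complement of the range of $\bigotimes_RJ_R$. We identify this range with $\bigotimes_R\cV_R$.

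Let $\mathcal K_p\subset\bigotimes_R\cV_R$ be the space of vectors that have $\phi_p$ as a tensor factor. Then $\ker f_p=T\mathcal K_p$, where $T$ is the product of the $T_R$ over any set of blocks that includes those at $p$. Taking all blocks shows that $\ker H'$ is one dimensional.

If two junctions $p,p'$ have no common block, then $f_p$ and $f_{p'}$ commute. Otherwise take the blocks at $p$ or $p'$, so that $\|T-1\|\leq K\varepsilon$. The projections onto $T\mathcal K_p$, $T\mathcal K_{p'}$ and their intersection $T(\mathcal K_p\cap\mathcal K_{p'})$ are within $K\varepsilon$ of the projections onto $\mathcal K_p$, $\mathcal K_{p'}$ and $\mathcal K_p\cap\mathcal K_{p'}$. The projections onto $\mathcal K_p$ and $\mathcal K_{p'}$ commute. Hence
\[
\theta:=\|(1-f_p)(1-f_{p'})-(1-f_p)\wedge(1-f_{p'})\|\leq K\varepsilon .
\]
For any two projections, \cite[Lemma 6.3]{FNW} gives $f_pf_{p'}+f_{p'}f_p\geq-\theta(f_p+f_{p'})$ with this $\theta$. Each junction shares a block with fewer than $3^\nu$ others. Expanding the square, we get $(H')^2\geq(1-3^\nu K\varepsilon)H'\geq H'/2$.
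\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:corr}]
We use the inductive form of the cluster expansion, due to Dobrushin \cite{Dob}. Let $\omega$ be the state given by $\bigotimes_p\phi_p$, and put $Y_R=W_R^*W_R-1$. Call two blocks adjacent if they share a junction. Then $\omega$ factorizes over operators supported on mutually non-adjacent sets of blocks. For a set $\Gamma$ of blocks, let $\overline\Gamma$ consist of $\Gamma$ and the blocks adjacent to it, so that $|\overline\Gamma|\leq3^\nu|\Gamma|$.

A given block lies in at most $(e3^\nu)^t$ connected sets of $t$ blocks. So there is $\eta>0$, depending only on $\nu$, such that
\begin{equation}\label{eq:eta}
\sum_{\Gamma\ni R\text{ connected}}(2^{3^\nu}\eta)^{|\Gamma|}\leq\tfrac12 .
\end{equation}
For complex numbers $z_R$ with $|z_R|\leq\eta/\varepsilon$ and a set $\mathcal U$ of blocks, put
\[
\mathcal Z(\mathcal U)=\omega\Big(\prod_{R\in\mathcal U}(1+z_RY_R)\Big).
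\]
For $R\in\mathcal U$ we have
\[
\mathcal Z(\mathcal U)=\mathcal Z(\mathcal U\setminus\{R\})+\sum_{\substack{R\in\Gamma\subset\mathcal U\\ \Gamma\text{ connected}}}\omega\Big(\prod_{R'\in\Gamma}z_{R'}Y_{R'}\Big)\,\mathcal Z(\mathcal U\setminus\overline\Gamma).
\]
By \eqref{eq:eta} and induction on $|\mathcal U|$, it follows that
\begin{equation}\label{eq:ratio}
|\mathcal Z(\mathcal U)|\geq\tfrac12|\mathcal Z(\mathcal U\setminus\{R\})|>0 .
\end{equation}

Let $\mathcal B$ be the set of all blocks, and $\mathcal X$ the set of those that meet $\Sigma$. Put $W=\bigotimes_{R\in\mathcal X}W_R$ and
\[
F_O(z)=\mathcal Z(\mathcal B)^{-1}\,\omega\Big(W^*OW\prod_{R\notin\mathcal X}(1+z_RY_R)\Big).
\]
By \eqref{eq:cdl}, $F_O(1,\dots,1)=\langle O\rangle$. Expand the product, and group the terms by the union $\Gamma$ of the components adjacent to $\mathcal X$. The other components sum to $\mathcal Z(\mathcal B\setminus\overline{\Gamma\cup\mathcal X})$. Each component of $\Gamma$ contains a block of $\overline{\mathcal X}$. So \eqref{eq:eta} and \eqref{eq:ratio} give, on the whole polydisc,
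\[
|F_O(z)|\leq\|W^*OW\|\,2^{|\overline{\mathcal X}|}\,(3/2)^{|\overline{\mathcal X}|}\leq K^{|\Sigma|}\|O\| .
\]

Define $\mathcal X'$, $F_{O'}$ and $F_{OO'}$ in the same way, and put $f=F_{OO'}-F_OF_{O'}$. If the blocks with $z_R\neq0$ do not connect $\mathcal X$ to $\mathcal X'$, then all numerators and denominators factorize, and $f(z)=0$. A connecting chain has at least $r/(2\ell)-2\geq r/(4\ell)$ blocks. So every monomial in the Taylor series of $f$ has degree at least $r/(4\ell)$. The Schwarz lemma for $z\mapsto f(z,\dots,z)$ gives
\[
|f(1,\dots,1)|\leq2K^{|\Sigma|+|\Sigma'|}\|O\|\,\|O'\|\,(\varepsilon/\eta)^{r/(4\ell)} .
\]
Finally, $\varepsilon/\eta\leq D^{-1/20}$, and $\ell\leq15\nu\log D/\log\min(d,D)$ by \eqref{eq:k}.
\end{proof}

\begin{remark}
The bound on the gap of $H'$ also holds with $T_R^t$ in place of $T_R$, for $0\leq t\leq1$. So a path of uniformly gapped local Hamiltonians joins $\psi_N$ to the state $(\bigotimes_RJ_R)\bigotimes_p\phi_p$. That state is obtained from a product state by isometries acting on single blocks. In this sense a random PEPS lies in the trivial phase.
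\end{remark}

\begin{remark}\label{rem:range}
Let $\Lambda$ be a cube of side $t$, where $d^t\leq D$. Then $h_\Lambda=0$ almost surely, so no parent Hamiltonian of this range can single out $\psi_N$. Surjectivity of $V_\Lambda$ is a Zariski open condition on $A$, so one example is enough to see this. Embed $[d]^t$ in $[D]$. Let $A$ have the entry $1$ when the two legs in direction $\ee_1$ carry the words $(y_1,\dots,y_t)$ and $(y_2,\dots,y_t,1)$, the physical index is $y_1$, and all other legs carry a fixed index. Let all other entries be $0$. The boundary legs can then prescribe any physical word on each line in direction $\ee_1$, so $V_\Lambda$ is surjective.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BKNPW1} A. S. Bandeira, D. Kunisky, P. Nizi\'c-Nikolac, L. Pesenti and R. Wang, \emph{Matrix concentration and equivalent operators on Fock spaces}, arXiv:2610.01982.

\bibitem{BKNPW2} A. S. Bandeira, D. Kunisky, P. Nizi\'c-Nikolac, L. Pesenti and R. Wang, \emph{Convergence of Kikuchi matrices to $\Gamma$-independent and $q$-Gaussian limits}, arXiv:2610.02008.

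\bibitem{CF} M. Caspers and P. Fima, \emph{Graph products of operator algebras}, J. Noncommut. Geom. 11 (2017), 367--411.

\bibitem{CGVvH} C.-F. Chen, J. Garza-Vargas and R. van Handel, \emph{A new approach to strong convergence II. The classical ensembles}, arXiv:2412.00593.

\bibitem{CPSV} J. I. Cirac, D. P\'erez-Garc\'ia, N. Schuch and F. Verstraete, \emph{Matrix product states and projected entangled pair states: concepts, symmetries, theorems}, Rev. Mod. Phys. 93 (2021), 045003.

\bibitem{CL} J. Crisp and M. Laca, \emph{On the Toeplitz algebras of right-angled and finite-type Artin groups}, J. Aust. Math. Soc. 72 (2002), 223--245.

\bibitem{Dob} R. L. Dobrushin, \emph{Estimates of semi-invariants for the Ising model at low temperatures}, Amer. Math. Soc. Transl. Ser. 2, 177 (1996), 59--81.

\bibitem{FNW} M. Fannes, B. Nachtergaele and R. F. Werner, \emph{Finitely correlated states on quantum spin chains}, Comm. Math. Phys. 144 (1992), 443--490.

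\bibitem{GG} S. Gonz\'alez-Garc\'ia, S. Sang, T. H. Hsieh, S. Boixo, G. Vidal, A. C. Potter and R. Vasseur, \emph{Random insights into the complexity of two-dimensional tensor network calculations}, Phys. Rev. B 109 (2024), 235102.

\bibitem{GW} Z.-C. Gu and X.-G. Wen, \emph{Tensor-entanglement-filtering renormalization approach and symmetry-protected topological order}, Phys. Rev. B 80 (2009), 155131.

\bibitem{HP} U. Haagerup and G. Pisier, \emph{Bounded linear operators between $C^*$-algebras}, Duke Math. J. 71 (1993), 889--925.

\bibitem{Hastings} M. B. Hastings, \emph{The asymptotics of quantum max-flow min-cut}, Comm. Math. Phys. 351 (2017), 387--418.

\bibitem{Hayden} P. Hayden, S. Nezami, X.-L. Qi, N. Thomas, M. Walter and Z. Yang, \emph{Holographic duality from random tensor networks}, J. High Energy Phys. 11 (2016), 009.

\bibitem{HJL} N. Hunter-Jones and M. Lemm, \emph{Two classes of quantum spin systems that are gapped on any bounded-degree graph}, arXiv:2509.22438.

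\bibitem{Janson} S. Janson, \emph{Gaussian Hilbert Spaces}, Cambridge University Press, 1997.

\bibitem{JL} I. Jauslin and M. Lemm, \emph{Random translation-invariant Hamiltonians and their spectral gaps}, Quantum 6 (2022), 790.

\bibitem{JC} Y. Jia and \'A. Capel, \emph{A generic quantum Wielandt's inequality}, Quantum 8 (2024), 1331.

\bibitem{KLP} M. J. Kastoryano, A. Lucia and D. P\'erez-Garc\'ia, \emph{Locality at the boundary implies gap in the bulk for 2D PEPS}, Comm. Math. Phys. 366 (2019), 895--926.

\bibitem{LPG} C. Lancien and D. P\'erez-Garc\'ia, \emph{Correlation length in random MPS and PEPS}, Ann. Henri Poincar\'e 23 (2022), 141--222.

\bibitem{MPS} J. A. Mingo, M. Popa and K. Szpojankowski, \emph{Asymptotic $*$-distribution of permuted Haar unitary matrices}, arXiv preprint, June 2020.

\bibitem{Mlot} W. M{\l}otkowski, \emph{$\Lambda$-free probability}, Infin. Dimens. Anal. Quantum Probab. Relat. Top. 7 (2004), 27--41.

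\bibitem{MGSC} A. Moln\'ar, Y. Ge, N. Schuch and J. I. Cirac, \emph{A generalization of the injectivity condition for projected entangled pair states}, J. Math. Phys. 59 (2018), 021902.

\bibitem{Scarpa} G. Scarpa, A. Moln\'ar, Y. Ge, J. J. Garc\'ia-Ripoll, N. Schuch, D. P\'erez-Garc\'ia and S. Iblisdir, \emph{Projected entangled pair states: fundamental analytical and numerical limitations}, Phys. Rev. Lett. 125 (2020), 210504.

\bibitem{SPC} N. Schuch, D. P\'erez-Garc\'ia and J. I. Cirac, \emph{Classifying quantum phases using matrix product states and projected entangled pair states}, Phys. Rev. B 84 (2011), 165139.

\bibitem{Shl} D. Shlyakhtenko, \emph{Failure of strong convergence of matrices with fermionic entries}, arXiv:2606.28648.

\bibitem{VWPC} F. Verstraete, M. M. Wolf, D. P\'erez-Garc\'ia and J. I. Cirac, \emph{Criticality, the area law, and the computational power of projected entangled pair states}, Phys. Rev. Lett. 96 (2006), 220601.

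\end{thebibliography}
\end{document}
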